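# The Bit Complexity of Distributed Smooth Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, how many bits $n$ clients must send to find an $\varepsilon$-stationary point of the average of their smooth nonconvex functions in high dimension $d$. With $T=L\Delta/\varepsilon^2$, the answer is $\Theta(ndT)$ for deterministic protocols and $\Theta(dT\min\{\sqrt n,T\})$ for randomized ones. The lower bounds hold for all interactive protocols, with no assumption on the algorithm or the compressor. So in the worst case, error feedback with greedy sparsification cannot beat quantized gradient descent, and the $\sqrt n$ saving of MARINA is optimal. We also give the tight answer when features are rare.

For two clients with convex quadratics we prove a lower bound of $\Omega(d\min\{d,\sqrt\kappa\log(1/\varepsilon)\})$ bits. Up to logarithms, this closes the factor-$d$ gap left by Tsitsiklis and Luo in 1987.

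## 1. Introduction

### 1.1 Model

Client $i\in[n]$ knows $f_i:\mathbb R^d\to\mathbb R$, and $f=\frac1n\sum_i f_i$.

A *deterministic protocol* is a binary tree. At each internal node, a specified client announces one bit, which may be any measurable function of its input. Each leaf specifies an output. The *cost* is the depth of the tree. A *randomized protocol* is a distribution over such trees.

Thus we count only the bits sent by clients. Local computation, shared randomness and server broadcasts are free. The inputs leading to a given node form a product set, called a *rectangle*. All implied constants below are absolute.

### 1.2 Nonconvex problems

We use the rare-features setting of Richtárik, Gasanov and Burlachenko [1]. The function $f_i$ depends only on a publicly known set $J_i$ of at most $r$ coordinates. Each coordinate lies in at most $c$ of these sets, where $2\le c\le n$. The usual dense problem is the case $c=n$, $r=d$.

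We assume that each $f_i$ is $L$-smooth (has $L$-Lipschitz gradient), that $f(0)-\inf f\le\Delta$, and that $\|\nabla f_i(0)\|^2\le L\Delta$. The last condition bounds the cost of sending the initial gradients. The task is to output $x$ with $\|\nabla f(x)\|\le\varepsilon$.

For vectors $v_i$ supported on $J_i$, and for any $x$,
$$\Big\|\sum_i v_i\Big\|^2\le c\sum_i\|v_i\|^2,\qquad \sum_i\|x_{J_i}\|^2\le c\|x\|^2. \tag{1}$$
Hence $f$ is $L_f$-smooth with $L_f=cL/n$. Gradient descent (GD) therefore takes $O(T)$ steps and sends $O(nrT)$ numbers, where
$$T=L_f\Delta/\varepsilon^2 .$$

Let $\mathsf D$ and $\mathsf R$ be the optimal deterministic and randomized costs for the worst pattern $(J_i)$. Randomized protocols must succeed with probability $2/3$.

**Theorem 1.** *There is an absolute constant $C_0$ such that, if $T\ge C_0$ and $r\ge C_0T\log(nT)$, then*
$$\mathsf D=\Theta(nrT),\qquad \mathsf R=\Theta\Big(\frac{nrT}{c}\min\{\sqrt c,\,T\}\Big).$$
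*In the dense case, $\mathsf D=\Theta(ndT)$ and $\mathsf R=\Theta(dT\min\{\sqrt n,T\})$.*

The question behind [1] is whether error feedback with TopK can provably beat GD. That paper concludes that EF21 [2] does so when $\sqrt{c/n}\,L_+\le L_*$. Here $L_+$ is the mean-square smoothness constant of the $f_i$, and $L_*$ is the smoothness constant of $f$. By (1), however, the best $L_*$ always satisfies $L_*\le\sqrt{c/n}\,L_+$. So the bound of [1] can at best tie GD.

Theorem 1 shows that no better analysis exists for this class. In the worst case, no deterministic method saves more than the word length over GD, however rare the features are. For $T\ge\sqrt c$, randomization saves a factor of exactly $\Theta(\sqrt c)$. Rare features thus *reduce* the possible gain from compression.

### 1.3 Convex problems

**Theorem 2.** *Let $d,\kappa\ge C_0$ and $0<\varepsilon\le\kappa^{-2}$. Two clients hold $1$-smooth convex quadratics with a common minimizer $x^*$, where $\|x^*\|\le1$, and $f$ is $(1/\kappa)$-strongly convex. Every randomized protocol that guarantees $\mathbb E\|\hat x-x^*\|^2\le\varepsilon^2$ has cost*
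$$\Omega\big(d\min\{d,\ \sqrt\kappa\log(1/\varepsilon)\}\big).$$

Accelerated GD exchanges $O(\sqrt\kappa\log(1/\varepsilon))$ gradients. When this number is at most $d$, it is therefore optimal up to the word length.

**Corollary 3.**

*(a) Deterministically minimizing the average of two convex $O(1)$-Lipschitz functions on the unit ball, to error $d^{-11}$, costs $\Omega(d^2)$ bits.*

*(b) Let two clients split the rows of a $d\times d$ system $Mw=v$ with $\|v\|\le1$ and condition number at most $\chi$, where $C_0\le\chi\le d/\log d$. Finding $w$ with $\|Mw-v\|\le1/4$, with probability $2/3$, costs $\Omega(d\chi)$ bits.*

### 1.4 Best previous results

**Nonconvex upper bounds.** In the dense case, GD and EF21 send $O(ndT)$ numbers. MARINA and DASHA [3] send $O(nd+\sqrt n\,dT)$ numbers in high dimension.

**Lower bounds in restricted models.** Known bounds on rounds or transmitted coordinates assume span or zero-respecting algorithms, often with prescribed or adversarial compressors [4–7]. Tight analyses of particular error-feedback algorithms appear in [8].

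In oracle models, the lower bounds are $\Omega(T)$ gradients [9], $\Omega(\sqrt n\,T)$ component gradients under individual smoothness [10], and $\Omega(\sqrt\kappa\log(1/\varepsilon))$ matrix-vector products [11]. These do not constrain clients who know their whole function and may encode it arbitrarily.

**Unrestricted lower bounds.** For two convex functions, Tsitsiklis and Luo [12] proved a lower bound of $\Omega(d\log(d/\varepsilon))$ bits. They also gave a protocol using $d^2\,\mathrm{polylog}(d/\varepsilon)$ bits. Alistarh and Korhonen [13] proved a bound of order $nd$ times a logarithm for point-to-point communication, and left the dependence on $\kappa$ open.

Quadratic bounds for linear systems were known for exact or multiplicative-error solutions [14], and for one-pass algorithms [15]. Related bounds concern the estimation of a single mean [16] and discrete local search [17]. To my knowledge, no unrestricted bound for the problems above multiplied $d$ by a power of $T$ or $\kappa$.

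**What is new.** The contribution is the lower bounds. The upper bounds in Theorem 1 are variants of known methods, arranged to avoid logarithmic factors. Two questions remain open: the nonconvex problem in dimension well below $T$, and the dependence on $n$ in the convex problem.

## 2. Upper bounds in Theorem 1

We combine the gradient tracking of EF21 with the recursive estimator of SPIDER [18] and MARINA. Put
$$\varepsilon'=\varepsilon/20,\qquad S=\lceil L_f\Delta/\varepsilon'^2\rceil=O(T),\qquad \lambda=\varepsilon'\sqrt{n/c}.$$
Start at $x_0=0$. Given a public estimate $g_t=\nabla f(x_t)+e_t$, move a distance $\varepsilon'/L_f$ in the direction $-g_t$ (in any direction if $g_t=0$). Summing the smoothness inequality over $S$ steps gives
$$\frac1S\sum_{t<S}\|\nabla f(x_t)\|\le\frac32\varepsilon'+\frac2S\sum_{t<S}\|e_t\|. \tag{2}$$

Suppose $x$ and $x'$ are at most $q$ steps apart. The public numbers $b_i=L\|(x-x')_{J_i}\|$ bound $\|\nabla f_i(x)-\nabla f_i(x')\|$. By (1), their mean is at most $q\lambda$.

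**Tracking.** Every $q$ steps, client $i$ publishes a vector $\tilde g_i$ supported on $J_i$ and within $q\lambda$ of its gradient. It does so by naming a point in a $q\lambda$-net of the ball of radius $q\lambda+b_i$ around the previous $\tilde g_i$. One update costs
$$\sum_i\big\lceil r\log_2(3+2b_i/(q\lambda))\big\rceil=O(nr)$$
bits. Since $\|\nabla f_i(0)\|\le\sqrt S\lambda$, the total for $q\le S$, including initialization, is $O(nrS/q)$. If $q=S$, we take $\tilde g_i=0$ at no cost.

**Deterministic protocol.** Take $q=1$ and $g_t=\frac1n\sum_i\tilde g_i$. Then $\|e_t\|\le\varepsilon'$ by (1). By (2), the iterate with the smallest $\|g_t\|$ has gradient norm at most $5.5\varepsilon'$. The cost is $O(nrT)$.

**Sampling.** Suppose client $i$ holds $v_i$ supported on $J_i$, with a public bound $\|v_i\|\le b_i$. Let $\bar b$ be the mean of the $b_i$. Publicly draw $i$ with probability proportional to $b_i$, and draw a standard Gaussian vector $Z$ on $J_i$. Client $i$ sends a random sign $\xi$ with mean $(\|v_i\|/b_i)\operatorname{sign}\langle Z,v_i\rangle$.

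Then $\sqrt{\pi/2}\,\bar b\,\xi Z$ is an unbiased estimate of $\frac1n\sum_i v_i$. Averaging $B$ repetitions costs $B$ bits and has variance at most $2\bar b^2r/B$.

**Randomized protocol.** Take $q=\min\{\lceil\sqrt c\rceil,S\}$ and $B=\lceil qnr/c\rceil$.

- Every $q$ steps, update the $\tilde g_i$. Let $g_t$ be their mean plus a $qB$-bit estimate of the mean of $\nabla f_i(x_t)-\tilde g_i$.
- At all other steps, add to $g_{t-1}$ a $B$-bit estimate of $\nabla f(x_t)-\nabla f(x_{t-1})$.

The estimation errors are martingale differences, so
$$\mathbb E\|e_t\|^2\le2\varepsilon'^2+q\cdot2\varepsilon'^2/q=4\varepsilon'^2.$$
By (2) and Markov's inequality, a uniformly random iterate is $\varepsilon$-stationary with probability at least $2/3$. The cost is $O(Sqnr/c)$, as required. ∎

## 3. From puzzles to stationary points

### 3.1 Puzzles

There are players $0,1,\dots,m$. Player $0$ is Alice and player $1$ is Bob. A *puzzle* consists of:

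- sets $A,B\subseteq[M]$, held by Alice and Bob respectively;
- a *table*, held by Alice, containing a list $W_h$ of points in $\mathbb R^p$ for each $h\in[M]$;
- *shares* $X_1,\dots,X_m\in\mathbb R^p$, where player $i$ holds $X_i$. Their mean is denoted by $u$.

The puzzle is *$\sigma$-valid with answer $h$* if:

- $A\cap B=\{h\}$;
- the table is *separated*, meaning that any two entries are at distance greater than $1$;
- $\|X_i\|\le\sigma$ for all $i$, and $\|u\|\le2$;
- $u$ is within $1/8$ of an entry of $W_h$.

The players can find $h$ by estimating $u$ and looking it up in the table. Once found, $h$ can be checked using $A$ and $B$ alone.

**Proposition 4.** *Let $p\ge C_1\log(2Km)$ for a large absolute constant $C_1$, and let $M=10^8Kmp$. Consider protocols that receive $K$ $\sigma$-valid puzzles and must answer at least half of them correctly.*

*(a) If $\sigma=2\sqrt m$, success with probability $2/3$ costs $\Omega(Kmp)$ bits.*

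*(b) If $\sigma=1$ and $m\ge64$, deterministic protocols cost $\Omega(Kmp)$ bits.*

We prove this in Section 4.

### 3.2 Encoding many puzzles in one function

Giving each puzzle its own $p$ coordinates would only yield a bound linear in the dimension. Instead, all puzzles share one $p$-dimensional register. The first unsolved puzzle controls the register. Its answer is then stored, and checked, in $O(\log M)$ further coordinates.

**Lemma 5.** *There is an absolute constant $\delta>0$ with the following property. For $\sigma\ge1$, any $K$ $\sigma$-valid puzzles define a function $F=\sum_{j=0}^mF^{(j)}$ of $p+O(K\log M)$ variables, where $F^{(j)}$ depends only on player $j$'s input, such that:*

1. *$F^{(0)}$ and $F^{(1)}$ are $O(\sigma)$-smooth, with gradients of norm $O(\sqrt K)$ at $0$. For $j\ge2$, $F^{(j)}$ is $O(\sigma/m)$-smooth and $\nabla F^{(j)}(0)=0$.*
2. *$F(0)-\inf F=O(K)$.*
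3. *A fixed decoding rule recovers all $K$ answers from any point where $\|\nabla F\|\le\delta^3$.*

**Proof.** Add a public puzzle numbered $0$. It has $A_0=B_0=\{1\}$, all shares zero, and a single table entry, the point $0$ in list $1$. Sums over $k$ run from $0$ to $K$.

*Building blocks.* Fix a smooth $\beta:\mathbb R\to[0,1]$ with $\beta=1$ on $(-\infty,\frac14]$, $\beta=0$ on $[\frac12,\infty)$, and $\beta'<0$ in between. In any dimension, define
$$\rho(v)=\frac v{\|v\|}\int_0^{\|v\|}\beta(a/12)\,da,\qquad\rho(0)=0.$$
This map is the identity for $\|v\|\le3$. It satisfies $\|\rho\|\le6$, its Jacobian $D\rho$ is symmetric with norm at most $1$, and its second derivative is $O(1)$.

Fix unit vectors $e_1,\dots,e_M$ in dimension $O(\log M)$ with pairwise distances greater than $1$. Normalized random sign vectors have this property with positive probability. Put
$$V_A(z)=1-\sum_{h\in A}\beta(\|z-e_h\|),\qquad V_k=V_{A_k}+V_{B_k},$$
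$$H_k(y)=\sum_h\sum_{w\in W_{kh}}\beta(\|y-w\|)\,e_h.$$
In each sum the bumps have disjoint supports. So these functions and their first two derivatives are $O(1)$, and $\|H_k\|\le1$.

*Gates.* For $t\in\mathbb R^{K+1}$, set $S_{-1}=0$ and
$$q_k=\beta(t_k)^2,\qquad S_k=\sum_{j\le k}q_j,\qquad g_k(t)=\beta(S_{k-1})-\beta(S_k).$$
Then $g_k\ge0$ and $\sum_kg_k\le1$. We claim that, along any unit-speed line,
$$\sum_k\big(|\dot g_k|+|\ddot g_k|\big)=O(1). \tag{3}$$

If $S_{k-1}>\frac12$, then $g_k$ vanishes nearby. The remaining indices form an initial segment $J$ with $\sum_Jq_k\le\frac32$. We have $|\dot q_k|=O(\sqrt{q_k}\,|\dot t_k|)$ and $|\ddot q_k|=O(\dot t_k^2)$. By Cauchy–Schwarz, $\sum_J(|\dot q_k|+|\ddot q_k|)=O(1)$. Now write
$$g_k=-q_k\int_0^1\beta'(S_{k-1}+aq_k)\,da.$$
For $k\in J$, the integral and its first two derivatives along the line are $O(1)$. This proves (3).

*The function.* The variables are the register $y\in\mathbb R^p$, records $z_k$ in the space of the $e_h$, and scalars $t_k$. Define
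$$\begin{aligned}F={}&\sum_k\Big[\rho(t_k)\big(V_k(z_k)-\tfrac12\big)+\frac{\operatorname{dist}(t_k,[0,1])^2}{2\delta^3}\Big]\\&+\delta\Big[\tfrac12\|y\|^2-\sum_kg_k(t)\langle u_k,\rho(y)\rangle\Big]\\&+\delta^2\sum_k\Big[\tfrac12\|z_k\|^2-g_k(t)\langle H_k(y),\rho(z_k)\rangle\Big].\end{aligned}$$
Player $j\ge1$ takes $-\frac\delta m\sum_kg_k\langle X_{kj},\rho(y)\rangle$. Bob also takes $\sum_k\rho(t_k)V_{B_k}(z_k)$. Alice takes the rest.

The ungated terms are $O(1)$-smooth because they are separable across blocks of variables. For the gated terms, (3) and the product rule give the required bounds on all second directional derivatives. Near the origin only $g_0$ is nonzero, so the share terms vanish there. This proves property 1. Property 2 holds because $F(0)=0$ and $F\ge-O(K)$.

*Stationary points.* Suppose $\|\nabla F\|\le\delta^3$. In the rest of this proof, implied constants do not depend on $\delta$, and $\delta$ is sufficiently small. Let $h_k$ be the answer to puzzle $k$.

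If $V_k(z)<1$, then $z$ lies in a bump of both $V_{A_k}$ and $V_{B_k}$. Hence $\|z-e_{h_k}\|<\frac12$, and on this ball $V_k=2-2\beta(\|z-e_{h_k}\|)$. In particular, for an absolute $\lambda_0>0$,
$$V_k(z)\in[\tfrac14,\tfrac34]\ \Longrightarrow\ \tfrac14<\|z-e_{h_k}\|<\tfrac12\ \text{ and }\ \nabla V_k(z)=\lambda(z-e_{h_k})\text{ with }\lambda\ge\lambda_0. \tag{4}$$

Let $\bar t_k$ be the point of $[0,1]$ nearest to $t_k$. By (3),
$$\partial_{t_k}F=\rho'(t_k)\big(V_k(z_k)-\tfrac12\big)+\delta^{-3}(t_k-\bar t_k)+O(\delta).$$
Therefore $|t_k-\bar t_k|=O(\delta^3)$, so $\rho(t_k)=t_k$ and $\rho'(t_k)=1$. The same equation gives
$$t_k\ge0\Rightarrow V_k(z_k)\le\tfrac34,\qquad t_k\le1\Rightarrow V_k(z_k)\ge\tfrac14. \tag{5}$$
We also have
$$\nabla_{z_k}F=t_k\nabla V_k(z_k)+\delta^2\big(z_k-g_k\,D\rho(z_k)H_k(y)\big). \tag{6}$$
If $t_k\in[\frac14,1]$, then by (4) and (5) this vector has norm at least $\lambda_0/16-O(\delta^2)$, which is impossible. So no $t_k$ lies in $[\frac14,1]$.

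Suppose some $t_k<\frac14$, and take the first such $k$. Then $g_k=1$ and all other gates are zero, so
$$\nabla_yF=\delta\big(y-D\rho(y)u_k\big)+O(\delta^2).$$
It follows that $\|y\|\le2+O(\delta)<3$, and hence $y=u_k+O(\delta)$. By validity, $H_k(y)=e_{h_k}$. There are two cases.

- If $t_k<0$, then $|t_k|=O(\delta^3)$. So (6) gives first $\|z_k\|<3$ and then $z_k=e_{h_k}+O(\delta)$. Thus $V_k(z_k)=0$, contradicting (5).
- If $t_k\ge0$, then (4)–(6) give $\nabla_{z_k}F=(t_k\lambda+\delta^2)(z_k-e_{h_k})$. Its norm exceeds $\delta^2/4>\delta^3$, a contradiction.

So every $t_k>1$. By (5), $\|z_k-e_{h_k}\|<\frac12$. The nearest codeword to $z_k$ therefore gives the answer $h_k$. ∎

### 3.3 Lower bounds in Theorem 1

Form $G=\lfloor n/c\rfloor\ge n/(2c)$ disjoint blocks, each with $c$ clients and its own $r$ coordinates. Leftover clients get the zero function. Each block receives $K$ puzzles with $p=\lfloor r/2\rfloor$ and $M=10^8GKmp$, where $1\le m\le\lceil c/4\rceil$.

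Split each block into groups $0,\dots,m$. Groups $2,\dots,m$ have $\lceil c/(8m)\rceil$ clients each, which uses at most $3c/8$ clients. Split the rest as evenly as possible between groups $0$ and $1$, so that each has at least $c/8$ clients. Player $j$ simulates group $j$ in every block.

For a client $i$ in group $j$, let $F_i$ be $cF^{(j)}$ divided by the size of that group. The block average of the $F_i$ is the function $F$ of Lemma 5. For an absolute $\ell\ge1$:

- each $F_i$ is $\ell\sigma$-smooth;
- $\|\nabla F_i(0)\|^2\le\ell K$;
- $F(0)-\inf F\le\ell K$.

Set
$$a=2\delta^{-3}\varepsilon\sqrt{n/c},\qquad f_i(x)=\frac{a^2\ell\sigma}{L}F_i\Big(\frac{Lx}{a\ell\sigma}\Big),\qquad \zeta=\frac{\delta^6}{4\ell^2},\qquad K=\Big\lfloor\frac{\zeta T}\sigma\Big\rfloor.$$
Each $f_i$ is $L$-smooth. Since $a^2=4\delta^{-6}L\Delta/T$, we get $f(0)-\inf f\le\Delta$ and $\|\nabla f_i(0)\|^2\le L\Delta$. The hypothesis on $r$ ensures both $p+O(K\log M)\le r$ and $p\ge C_1\log(2GKm)$.

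Next,
$$\|\nabla f\|^2=(ac/n)^2\sum_{\text{blocks}}\|\nabla F\|^2.$$
If more than half of the blocks had $\|\nabla F\|>\delta^3$, this would exceed $\varepsilon^2$. So an $\varepsilon$-stationary point reveals at least half of the $GK$ answers, and Proposition 4 applies to these $GK$ puzzles.

*Randomized protocols.* Take $m=\min\{\lceil c/4\rceil,\lfloor\zeta T/2\rfloor^2\}$ and $\sigma=2\sqrt m$. Then $K\ge1$, and the cost is
$$\Omega(GKmp)=\Omega\big((n/c)\,rT\sqrt m\big),$$
which is the claimed bound.

*Deterministic protocols.* If $c\ge256$, take $m=\lceil c/4\rceil$ and $\sigma=1$. The cost is $\Omega(GKmp)=\Omega(nrT)$. If $c<256$, the randomized bound already has this order. ∎

## 4. Proof of Proposition 4

We may assume that the cost $C$ is at most $Kmp$. Extend the protocol arbitrarily to invalid inputs, and pad it so that all leaves have depth $C$. Set
$$\eta=10^{-7},\qquad N=\lceil e^{3\eta p}\rceil.$$
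Every list will have $N$ entries. We write $o(1)$ for quantities that tend to zero uniformly as $C_1\to\infty$. These include $\mathrm{poly}(K,m,p)\,e^{-\Omega(p)}$. Information is measured in nats.

Table entries will be drawn from $\gamma=\mathcal N(0,I_p/p)$, or uniformly from $\mathcal H=\{\pm p^{-1/2}\}^p$. In either case, a Chernoff bound shows that two independent points are within distance $1$ with probability at most $e^{-p/11}$. So $K$ tables with independent entries are all separated with probability $1-o(1)$.

To *plant* $s$ in a list means to overwrite a uniformly random entry with $s$.

### 4.1 Planting is hard to notice

Let $\omega(x)=x\sqrt{2\ln(1/x)}$. This function is concave on $[0,1]$.

**Lemma 6.** *If $\xi_1,\dots,\xi_N$ are independent and $R$ is any event, then*
$$\frac1N\sum_j\mathbb E\big|\Pr(R\mid\xi_j)-\Pr(R)\big|\le\frac{\omega(\Pr R)}{\sqrt N}.$$
*In particular, planting a point $s$ in an i.i.d. list changes $\Pr(R)$ by at most this amount, on average over $s$ drawn from the same law.*

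**Proof.** By independence, $\sum_j\mathrm{KL}(\mathcal L(\xi_j\mid R)\,\|\,\mathcal L(\xi_j))\le\ln(1/\Pr R)$. Apply Pinsker's inequality and Cauchy–Schwarz. After planting $s$, the probability of $R$ is $\frac1N\sum_j\Pr(R\mid\xi_j=s)$. ∎

Define a law $\mu_0$ on disjoint pairs $(A,B)$ as follows. Each $h\in[M]$ independently receives a uniform owner $U_h\in\{\text{Alice},\text{Bob}\}$ and a fair bit $\xi_h$. It joins its owner's set if $\xi_h=1$. Let $\mu_h$ be the law obtained by then adding $h$ to both sets.

The next lemma is a version of Razborov's corruption lemma [19].

**Lemma 7.** *Let $R$ be a rectangle in $(A,B)$, possibly depending on further randomness independent of $(A,B)$. Then*
$$\frac1M\sum_h\big(\mu_0(R)-\mu_h(R)\big)_+\le\frac{5\,\omega(\mu_0(R))}{\sqrt M}.$$

**Proof.** By Jensen's inequality it suffices to treat a fixed rectangle. Fix $h$ and the owners of all other elements. The two sets are now independent outside $h$.

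Let $p_{ab}$ be the probability of $R$ when the membership bits of $h$ in $A$ and $B$ are set to $a$ and $b$. It is a function of $a$ times a function of $b$, so $p_{00}p_{11}=p_{10}p_{01}$. Put $\Delta_h=|p_{10}-p_{00}|+|p_{01}-p_{00}|$. Since $xy\ge1-|1-x|-|1-y|$ for $x,y\ge0$, we have $p_{11}\ge p_{00}-\Delta_h$.

The conditional $\mu_0$-probability of $R$ is $\frac12p_{00}+\frac14(p_{10}+p_{01})\le p_{00}+\Delta_h/4$. Therefore
$$\mu_0(R)-\mu_h(R)\le\tfrac54\mathbb E\Delta_h=5\,\mathbb E\big|\mu_0(R\mid U,\xi_h)-\mu_0(R\mid U)\big|.$$
Apply Lemma 6 to the $M$ bits $\xi_h$ conditionally on $U$, and use the concavity of $\omega$. ∎

### 4.2 A Gaussian lemma

Put $\varrho=(1+1/256)^{-1/2}$ and $\eta'=(1-\varrho)\eta/2$.

**Lemma 8.** *Let $s,Z$ be independent with law $\gamma$, and let $u=s+Z/16$. Let $R$ be an event of positive probability that is conditionally independent of $s$ given $u$. Suppose that $\gamma(S)\le e^{-\eta p}$ and that*
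$$\mathrm{KL}\big(\mathcal L(u\mid s,R)\,\|\,\mathcal L(u\mid s)\big)\le\eta'p\quad\text{for all }s\in S.$$
*Then $\Pr(s\in S\mid R)\le e^{-\eta'p}$.*

**Proof.** Write $\Pr(s\in S\mid R)=e^{-x}$; we may assume this is positive. Let $\mu$ be the law of $(s,u)$, let $\mu'$ be its law given $R$, and let $\nu$ be its law given $R$ and $s\in S$. Put $D=\mathrm{KL}(\nu\|\mu)<\infty$. Let $D_s$ and $D_u$ be the corresponding divergences of the marginals.

The Gaussian vectors $s$ and $u$ have correlation $\varrho$. Nelson's hypercontractive inequality [20] states that
$$\mathbb E_\mu[\phi(s)\psi(u)]\le\|\phi\|_{1+\varrho}\|\psi\|_{1+\varrho}.$$
Take $\phi$ and $\psi$ to be the marginal density ratios raised to the power $1/(1+\varrho)$. The variational inequality $\mathbb E_\nu\ln(\phi\psi)\le D+\ln\mathbb E_\mu(\phi\psi)$ then gives
$$D_s+D_u\le(1+\varrho)D.$$

The chain rule and the hypothesis give $D-D_s\le\eta'p$. The laws $\mu$ and $\mu'$ have the same conditional law of $s$ given $u$, so $D-D_u\le\mathrm{KL}(\nu\|\mu')=x$. Adding the three inequalities gives
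$$(1-\varrho)D\le\eta'p+x.$$
Finally, $D\ge D_s\ge\ln(1/\gamma(S))\ge\eta p$. Hence $x\ge\eta'p$. ∎

### 4.3 Randomized protocols: part (a)

**The distribution $P$.** Independently for each puzzle $k$, draw $h_k$ uniformly, $(A_k,B_k)\sim\mu_{h_k}$, and $s_k\sim\gamma$. Fill the table with independent samples from $\gamma$, and plant $s_k$ in list $h_k$. The shares are
$$X_{ki}=s_k+\frac{\sqrt m}{16}Z_{ki},$$
with independent $Z_{ki}\sim\gamma$. Thus $u_k=s_k+\bar Z_k/16$, where $\bar Z_k=m^{-1/2}\sum_iZ_{ki}\sim\gamma$.

With probability $1-o(1)$, all $s_k$, $Z_{ki}$ and $\bar Z_k$ have norm at most $3/2$, and all tables are separated. In that case all puzzles are $2\sqrt m$-valid. Fix the protocol's coins so that the expected fraction of correct answers is at least $0.3$.

Let $\Pi_t$ be the node reached after $t$ bits, and let $\Pi=\Pi_C$. Suppose for a contradiction that $C\le\eta'Kmp/200$.

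**Step 1: some puzzle receives little information.** We use the direct-sum method of [21], together with the entropy power inequality as in the Gaussian CEO problem [22].

Let $\Lambda=(A_k,B_k,s_k)_{k\le K}$. Given $\Lambda$, the players' inputs are independent. They remain independent given $\Pi$, because a leaf is a rectangle.

The Shannon–Stam inequality [23] says that differential entropy satisfies $\mathsf h(m^{-1/2}\sum_iZ_i)\ge\frac1m\sum_i\mathsf h(Z_i)$ for independent vectors $Z_i$. Apply it conditionally on $(\Lambda,\Pi)$, and subtract both sides from $\mathsf h(\gamma)$. This gives
$$I(u_k;\Pi\mid\Lambda)\le\frac1m I(X_{k1},\dots,X_{km};\Pi\mid\Lambda).$$
Shares of different puzzles are independent given $\Lambda$. So the right sides sum to at most $H(\Pi)/m\le C/m$.

At most $K/10$ indices have $I(u_k;\Pi\mid\Lambda)>10C/(Km)$. Hence some $k$ satisfies
$$P(\text{answer }k\text{ is correct})\ge0.2,\qquad I(u_k;\Pi\mid\Lambda)\le\eta'p/20. \tag{7}$$
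Fix this $k$. Write $s=s_k$ and $u=u_k$, and let $\Lambda'$ be $\Lambda$ with $s$ omitted.

**Step 2: without the planted entry, the protocol fails.** Define $Q$ like $P$, except that $s$ is not planted in table $k$. Under $Q$, all other input data are independent of $(h_k,A_k,B_k)$.

Apply Lemma 7 to every leaf and sum. By Jensen's inequality, the total variation distance between the transcript laws under $\mu_h$ and $\mu_0$ is at most $5\sqrt{2C/M}$ on average over $h$. Therefore
$$Q(\text{answer }k\text{ is correct})\le1/M+5\sqrt{2C/M}\le0.01. \tag{8}$$

**Step 3: comparing $P$ and $Q$.** Condition on $\Lambda'$, and omit it from the notation. Given $s$, the probability of reaching a node $\pi$ factors as
$$P(\pi\mid s)=a_\pi(s)\,b_\pi(s),\qquad Q(\pi\mid s)=\bar a_\pi\,b_\pi(s).$$
The first factor is the probability that Alice's input is consistent with $\pi$. The second is the corresponding probability for all the other players. Define
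$$\Gamma(s,\pi)=\mathrm{KL}\big(\mathcal L(u\mid s,\pi)\,\|\,\mathcal L(u\mid s)\big).$$
This function is the same under $P$ and $Q$. It is zero at the root, and it does not change when Alice speaks.

Let
$$S_\pi=\{s:\ a_\pi(s)<0.99\,\bar a_\pi,\ \ \Gamma(s,\pi)\le\eta'p\}.$$
If $\bar a_\pi\ge e^{-C-p}$, then Lemma 6 and Markov's inequality give
$$\gamma(S_\pi)\le100\sqrt{2(C+p)/N}\le e^{-\eta p}.$$

The residuals $X_{ki}-u$ are jointly independent of $(s,u)$. So under $Q$, the transcript is conditionally independent of $s$ given $u$. Lemma 8 now gives $Q(s\in S_\pi\mid\pi)\le e^{-\eta'p}$ for these nodes. At each depth, the remaining nodes have total $Q$-probability at most $2^Ce^{-C-p}\le e^{-p}$. Thus
$$Q(s\in S_{\Pi_t}\text{ for some }t)\le(C+1)(e^{-\eta'p}+e^{-p})=o(1). \tag{9}$$

Stop the protocol at the first node where $\Gamma>\eta'p$, or at a leaf if there is no such node. Call the stopping node $\pi^*$. Given $(\Lambda',s)$, the stopping rule is the same under $P$ and $Q$.

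If $\Gamma(s,\pi^*)>\eta'p$, then the last speaker was not Alice. So $a_\pi(s)$ and $\bar a_\pi$ have the same values at $\pi^*$ as at its parent, where $\Gamma\le\eta'p$. In either case, (9) shows that $a_{\pi^*}(s)\ge0.99\,\bar a_{\pi^*}$ with $Q$-probability $1-o(1)$.

Now average over $\Lambda'$. Let $\mathcal E$ be the event that $\Gamma(s,\pi^*)>\eta'p$, or that $\pi^*$ is a leaf whose answer $k$ is wrong. This event is determined by $(\Lambda,\pi^*)$, and $\Lambda$ has the same law under $P$ and $Q$. By (8), $Q(\mathcal E)\ge0.99$. Hence
$$P(\mathcal E)\ge0.99\,(0.99-o(1))>0.9.$$

On the other hand, by convexity of KL divergence, $\Gamma(s,\Pi_t)$ is a nonnegative submartingale under $P$. Its final mean is $I(u;\Pi\mid\Lambda)$. Doob's maximal inequality and (7) give $P(\mathcal E)\le0.05+0.8<0.9$. This contradiction proves (a). ∎

### 4.4 Deterministic protocols: part (b)

We adapt the thickness method of Raz and McKenzie, in the hitting-set form of Chattopadhyay, Koucký, Loff and Mukhopadhyay [24]. The key point is that a puzzle remains valid even if a small fraction of its shares are arbitrary.

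All shares and table entries lie in $\mathcal H$. Fix Bob's shares arbitrarily. Suppose for a contradiction that $C\le\eta Kmp/1000$.

For $\mathcal X\subseteq\mathcal H^I$, a *$k$-line* is a maximal nonempty subset of $\mathcal X$ whose points agree outside coordinate $k$. Call $\mathcal X$ *thick* if every line has at least $e^{-2\eta p}|\mathcal H|$ points. We use two facts.

**(F1)** Restricting coordinate $k$ to any subset of $\mathcal H$, and then deleting that coordinate, preserves thickness. Indeed, the lines in other directions through a surviving point survive whole and project injectively.

**(F2)** If $S\subseteq\mathcal H$ has density at least $e^{-2\eta p}$, then a uniform $s\in\mathcal H$ is within $1/16$ of $S$ with probability at least $1-e^{-2\eta p}$. Indeed, by McDiarmid's inequality, the Hamming distance to $S$ has mean at most $\sqrt\eta\,p$, and it exceeds $2\sqrt\eta\,p$ with probability at most $e^{-2\eta p}$. That Hamming distance corresponds to squared Euclidean distance $8\sqrt\eta<1/256$.

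**The adversary's state.** The adversary walks down the protocol tree. Each puzzle is *open* or *closed*. A closed puzzle has a chosen answer $h_k$ and a chosen point $s_k\in\mathcal H$. Initially all puzzles are open.

Let $\nu$ be the following law on sets and tables, independent across puzzles.

- An open puzzle has sets drawn from $\mu_0$ and an independent uniform table.
- A closed puzzle has sets drawn from $\mu_{h_k}$ and an independent uniform table with $s_k$ planted in list $h_k$.

Let $R$ be the rectangle of Alice's and Bob's inputs that are consistent with the current node and have separated tables. The adversary maintains
$$\nu(R)\ge2^{-1-\text{depth}-2(\text{number of closed puzzles})}. \tag{10}$$
In particular, $\ln(1/\nu(R))\le4Kmp$ throughout.

Each player $i\ge2$ may *drop* puzzles. Let $I_i$ be the set of open puzzles that $i$ has not dropped. The adversary maintains a nonempty thick set $\mathcal X_i\subseteq\mathcal H^{I_i}$, initially $\mathcal H^K$, with the following property:

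> Every point of $\mathcal X_i$ extends to an input in $\mathcal H^K$ that is consistent with the current node and satisfies $\|X_{ki}-s_k\|\le1/16$ for every closed $k$ not dropped by $i$.

Define the potential
$$\Psi=\sum_{i\ge2}\ln\big(|\mathcal H|^{|I_i|}/|\mathcal X_i|\big).$$
It is nonnegative, and initially zero. Until it reaches a leaf, the adversary performs the first applicable operation among the following three.

**1. Close** an open puzzle $k$ that has been dropped by $\lfloor m/64\rfloor$ players.

By Lemma 7 and (10), for at least half of the labels $h$, replacing $\mu_0$ by $\mu_h$ retains at least half of $\nu(R)$. Choose such a label as $h_k$. Next, a uniform $s_k\in\mathcal H$ has both of the following properties with probability $1-o(1)$.

- Planting $s_k$ in list $h_k$ retains at least half of $\nu(R)$. This follows from Lemma 6.
- For every $i$ with $k\in I_i$, at least half of the $k$-lines of $\mathcal X_i$ contain a point whose $k$-th coordinate is within $1/16$ of $s_k$. This follows from (F2), Markov's inequality and a union bound.

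Choose such an $s_k$. For each of these $i$, restrict coordinate $k$ to the ball of radius $1/16$ around $s_k$, and then delete that coordinate. The invariants are preserved, and $\Psi$ increases by at most $m\ln2$.

**2. Drop.** Suppose some $\mathcal X_i$ has more than $e^{\eta p}|\mathcal X_i|/|\mathcal H|$ lines in some direction $k$. Then player $i$ drops puzzle $k$, and we delete that coordinate from $\mathcal X_i$. This decreases $\Psi$ by more than $\eta p$.

**3. Advance one bit.** If Alice or Bob speaks, choose a child that retains at least half of $\nu(R)$.

If player $i\ge2$ speaks, fix an extension of each point of $\mathcal X_i$ and keep the points giving the majority bit. Then repeatedly remove lines with fewer than $e^{-2\eta p}|\mathcal H|$ points. Each line is removed at most once, and no drop was available. So at most a fraction $Ke^{-\eta p}\le1/4$ of the original $\mathcal X_i$ is removed this way. The result is thick, and $\Psi$ increases by at most $\ln4$.

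**Conclusion.** Since $\Psi\ge0$, at most $(2C+Km)/(\eta p)$ drops occur. So at the leaf, the number of closed puzzles is at most
$$\frac{128\,(2C+Km)}{\eta pm}<\frac K2.$$
Close all remaining puzzles by the procedure in operation 1, which uses only the invariants. Each time, choose $h_k$ different from the leaf's answer.

Finally, take a point of $R$ with positive $\nu$-mass, and an extension of a point of each $\mathcal X_i$. This input reaches the leaf. In each puzzle, all but at most $m/64+1\le m/32$ shares are within $1/16$ of $s_k$. Hence
$$\|u_k-s_k\|\le\tfrac1{16}+\tfrac2{32}=\tfrac18.$$
All puzzles are therefore $1$-valid, yet more than half of the answers are wrong. This proves (b), and completes the proof of Theorem 1. ∎

## 5. Convex quadratics

Notation in this section is independent of Sections 3 and 4. Inner products are conjugate-linear in the first argument.

The proof follows the generalized discrepancy method. We find a vector-valued function of the inputs that correlates with the minimizer, but has tiny mean on every large rectangle. The function is a coefficient of an adjugate matrix, so it is a combination of minors.

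### 5.1 A level-$k$ inequality for minors

Hypercontractive level-$k$ inequalities are a standard tool in communication complexity; see for example [25]. For minors, antisymmetry gives a much stronger moment bound than the usual one. Write $\wedge^kU$ for the matrix of $k\times k$ minors of $U$.

**Lemma 9.** *Let $U$ be a Haar-random $p\times p$ unitary matrix, and let $\mathcal A$ be an event of probability $\alpha>0$. For integers $1\le k\le p$ and $q\ge1$,*
$$\big\|\mathbb E[\wedge^kU\mid\mathcal A]\big\|_F\le\alpha^{-1/(2q)}\Big(\frac{41(k+q)}p\Big)^{k/2}.$$

**Proof.** For a unit vector $\xi\in\wedge^k\mathbb C^p\otimes\wedge^k\mathbb C^p$, put
$$P(X)=\sum_{|I|=|J|=k}\xi_{IJ}\det X_{IJ}.$$
By duality and Hölder's inequality, it suffices to show that $\|P(U)\|_{2q}^2\le(41(k+q)/p)^k$. We first treat a matrix $G$ with independent standard complex Gaussian entries.

*One contraction.* Let $\iota_a$ denote contraction with the $a$-th basis vector. On $\wedge^j\mathbb C^p$ we have $\sum_a\iota_a^*\iota_a=jI$ and $\|\sum_bv_b\iota_b\|\le\|v\|$. Define
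$$D_X=\sum_{a,b}X_{ab}\,\iota_a\otimes\iota_b.$$
Expanding the determinant shows that $D_X^k\xi=k!\,P(X)$.

Let $\tau\in\wedge^j\mathbb C^p\otimes\wedge^j\mathbb C^p$ be a unit vector. The Hermitian form $X\mapsto\|D_X\tau\|^2$ has trace $j^2$. Its eigenvalues are at most $j$, because
$$\|D_X\tau\|\le\sum_a\|X_{a\cdot}\|\,\|(\iota_a\otimes I)\tau\|\le\sqrt j\,\|X\|_F.$$
If $\lambda_i$ are these eigenvalues and $Y=\|D_G\tau\|^2$, then
$$\mathbb Ee^{Y/(2j)}=\prod_i\big(1-\lambda_i/(2j)\big)^{-1}\le e^{j}.$$
So $\Pr(Y>2j(j+t))\le e^{-t}$ for all $t\ge0$, which gives $\|Y\|_q\le2j(j+q)$.

*Decoupling.* Apply this bound successively to independent Gaussian matrices $G_k,\dots,G_1$. We obtain
$$\|D_{G_1}\cdots D_{G_k}\xi\|_{2q}^2\le k!\,(2(k+q))^k.$$
Let $G=k^{-1/2}\sum_jG_j$. The residuals $G_j-G/\sqrt k$ are independent of $G$, and their joint law is invariant under multiplication by a common phase. By multilinearity,
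$$\mathbb E[D_{G_1}\cdots D_{G_k}\xi\mid G]=k^{-k/2}\,k!\,P(G).$$
Jensen's inequality therefore gives
$$\|P(G)\|_{2q}^2\le\frac{k^k}{k!}(2(k+q))^k\le(2e(k+q))^k. \tag{11}$$

*From Gaussian to unitary.* In the polar decomposition $G=US$, the factor $U$ is Haar and independent of $S$. The law of $S$ is invariant under unitary conjugation. By Schur's lemma, $\mathbb E\wedge^kS=\lambda I$ for a scalar $\lambda$. Hence $\mathbb E[P(G)\mid U]=\lambda P(U)$.

Taking traces, and using the AM–GM and Jensen inequalities,
$$\lambda\ge\mathbb E|\det G|^{k/p}\ge\exp\big(\tfrac kp\,\mathbb E\ln|\det G|\big).$$
By Gram–Schmidt, $|\det G|^2$ is a product of independent Gamma variables with shapes $j=1,\dots,p$. The logarithm of the $j$-th has mean at least $\ln j-1$. So $\lambda^2\ge(p/e^2)^k$. Together with (11), Jensen's inequality and $2e^3<41$, this proves the claim. ∎

### 5.2 The test function

Fix a unit vector $b\in\mathbb C^p$ and $1\le k\le p$. Let $e_j(W)=\operatorname{tr}\wedge^jW$, the $j$-th elementary symmetric polynomial of the eigenvalues of $W$. Define
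$$\Phi(W)=\sum_{j=0}^k(-1)^{k-j}e_j(W)\,W^{k-j}b.$$

**Lemma 10.** *Let $E_v:\wedge^k\mathbb C^p\to\wedge^{k+1}\mathbb C^p$ denote exterior multiplication by $v$. For every unitary $W$,*
$$\langle v,\Phi(W)\rangle=\operatorname{tr}\big(E_v^*E_b\wedge^kW\big). \tag{12}$$
*If $W$ is Haar, then $\mathbb E\|\Phi\|^2\le(k+1)^2$ and, for integers $l\ge0$,*
$$\mathbb E\langle W^lb,\Phi\rangle=\begin{cases}(-1)^k(1-k/p),&l=k,\\0,&l\ne k.\end{cases}$$

**Proof.** Work in an orthonormal eigenbasis of $W$, with eigenvalues $\lambda_i$. The right side of (12) equals $\sum_i\bar v_ib_i\,e_k(\lambda_{-i})$, where $\lambda_{-i}$ omits $\lambda_i$. The identity $e_k(\lambda_{-i})=\sum_{j=0}^k(-\lambda_i)^{k-j}e_j(\lambda)$ now gives (12).

We use two classical facts. The Schur functions of partitions with at most $p$ rows are orthonormal under Haar measure. Also,
$$e_j=s_{(1^j)},\qquad \operatorname{tr}W^j=\sum_{i=0}^{j-1}(-1)^is_{(j-i,1^i)}.$$
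Thus $\|e_j\|_2=1$, and the norm bound follows from the triangle inequality. These facts also give $\mathbb E[e_j\,\overline{\operatorname{tr}W^j}]=(-1)^{j-1}$ for $1\le j\le k$.

The function $\Phi$ is homogeneous of degree $k$. So the correlation vanishes for $l\ne k$, by invariance under multiplying $W$ by a phase. For $l=k$, invariance under conjugation gives
$$\mathbb E\langle W^kb,\Phi\rangle=\frac1p\sum_{j=0}^k(-1)^{k-j}\,\mathbb E\big[e_j\,\overline{\operatorname{tr}W^j}\big]=(-1)^k\Big(1-\frac kp\Big).\qquad∎$$

### 5.3 Proof of Theorem 2

We may assume $\kappa\le d^2$, since decreasing $\kappa$ to $d^2$ shrinks the class and does not change the claimed bound. Put
$$p=\lfloor d/4\rfloor,\qquad\theta=4/\sqrt\kappa,\qquad z=1-\theta.$$
Let $A$ and $B$ be independent Haar unitary matrices. On $(x,y)\in\mathbb C^p\times\mathbb C^p\cong\mathbb R^{4p}$, define
$$f_1=\tfrac14\|y-Bx\|^2,\qquad f_2=\tfrac14\big\|x-zAy-\tfrac\theta2b\big\|^2.$$
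For any leftover coordinates, add one quarter of their squared norm to $f_1$.

**The instance is in the class.** Both functions are convex and $1$-smooth. Put $r_1=y-Bx$ and $r_2=x-zAy$. Then
$$(I-zAB)x=r_2+zAr_1,\qquad (I-zBA)y=r_1+Br_2.$$
Hence $\theta^2(\|x\|^2+\|y\|^2)\le4(\|r_1\|^2+\|r_2\|^2)$. So $f$ is strongly convex with parameter $\theta^2/16=1/\kappa$.

With $W=AB$, which is Haar, both functions vanish at
$$x^*=\frac\theta2\sum_{l\ge0}z^lW^lb,\qquad y^*=Bx^*.$$
This point lies in the unit ball.

Let $\hat x$ be the $x$-part of the protocol's output, projected onto the unit ball. Set
$$q=\lfloor p/700\rfloor,\qquad k=\min\Big\{q,\ \Big\lfloor\frac{\ln(1/\varepsilon)}{8\theta}\Big\rfloor\Big\}.$$

**An accurate output correlates with $\Phi$.** By Lemma 10 and Cauchy–Schwarz,
$$|\mathbb E\langle\hat x,\Phi(W)\rangle|\ge\tfrac14\theta z^k-(k+1)\varepsilon.$$
We have $z^k\ge e^{-2\theta k}\ge\varepsilon^{1/4}$ and $\theta\ge4\varepsilon^{1/4}$. For large $C_0$, it follows that
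$$(k+1)\varepsilon\le\varepsilon^{3/4}\ln(1/\varepsilon)\le\tfrac12\varepsilon^{1/2}\le\tfrac18\theta z^k.$$
Also $z\ge\frac12$. Since $\kappa\le d^2$, we have $k=\Omega(1/\theta)$, and so $2^{-k}\le\theta/8$. Therefore
$$|\mathbb E\langle\hat x,\Phi\rangle|\ge\tfrac18\theta z^k\ge4^{-k}. \tag{13}$$

**A short protocol does not.** Fix the coins of a protocol of cost $C$. Each leaf is a rectangle $R=\mathcal A\times\mathcal B$, on which $\hat x$ is a constant vector $v$ with $\|v\|\le1$.

We have $\wedge^k(AB)=(\wedge^kA)(\wedge^kB)$ and $\|E_v^*E_b\|\le1$. So (12) and Lemma 9 give
$$\big|\mathbb E[\langle v,\Phi\rangle\mid R]\big|\le\big\|\mathbb E[\wedge^kA\mid\mathcal A]\big\|_F\,\big\|\mathbb E[\wedge^kB\mid\mathcal B]\big\|_F\le\Pr(R)^{-1/(2q)}\,8^{-k},$$
because $41(k+q)/p\le82/700<1/8$.

There are at most $2^C$ leaves, so by concavity $\sum_R\Pr(R)^{1-1/(2q)}\le2^{C/(2q)}$. Summing over leaves and averaging over the coins gives
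$$|\mathbb E\langle\hat x,\Phi\rangle|\le2^{C/(2q)}\,8^{-k}.$$
Comparing with (13), we conclude that
$$C\ge2qk=\Omega\big(d\min\{d,\sqrt\kappa\log(1/\varepsilon)\}\big).\qquad∎$$

### 5.4 Proof of Corollary 3

(a) Take $\kappa=d^2$ and $\varepsilon=d^{-4}$. The hard functions are $2$-Lipschitz on the unit ball. By strong convexity, objective error $d^{-11}$ implies squared distance at most $2d^{-9}\le\varepsilon^2$ from the minimizer. The proof of Theorem 2 now gives $\Omega(d^2)$.

(b) Take $\kappa=\chi^2$. The hard instance has the form $f(w)=\frac18\|Mw-v\|^2$, where $M$ is square with singular values in $[\theta/2,2]$. Its condition number is therefore at most $\chi$.

Suppose a protocol of cost $C$ solves the task in (b). Start from $w=0$ and $j=0$. Given a public $w$ with $\|Mw-v\|\le2^{-j}$, run the protocol with right side $2^j(v-Mw)$. Each client then uses one bit to report whether its part of the new residual has norm at most $1/4$. If both do, add $2^{-j}$ times the output to $w$ and increase $j$.

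Each attempt succeeds with probability at least $2/3$. By a Chernoff bound, $O(\log\chi)$ attempts bring $w$ within $\chi^{-5}$ of the solution with probability at least $1-\chi^{-10}$. After projection onto the unit ball, the mean squared error is at most $5\chi^{-10}\le\kappa^{-4}$.

The proof of Theorem 2, with $\varepsilon=\kappa^{-2}$, gives $(C+2)\log\chi=\Omega(d\chi\log\chi)$. Hence $C=\Omega(d\chi)$. ∎
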